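\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fuc}{(F_{\rm uc})}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\disp}{disp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title[Banach fixed point properties]{Banach fixed point properties for groups graded by root systems}
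\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi$ be a reduced irreducible classical root system of rank at least $2$, and let $R$ be a finitely generated ring, commutative unless $\Phi$ has type $A$. Ershov, Jaikin-Zapirain and Kassabov proved that the Steinberg group $\St_\Phi(R)$ has property $(T)$. We show that all its affine isometric actions on uniformly convex Banach spaces have fixed points. This adds noncommutative rings and type $B_2$ to a theorem of Oppenheim, and it yields Mimura's conjecture on super-expanders of unbounded rank. For $\St_n(R)$ we also treat every Banach space of nontrivial type, provided $n$ is large in terms of the space and the number of generators of $R$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
Rings are associative and unital, groups are discrete, and Banach spaces are real. A group has \emph{property $(F_E)$} if each of its affine isometric actions on the Banach space $E$ has a fixed point. It has \emph{property $\Fuc$} if this holds for all uniformly convex $E$. For countable groups, the same requirement for Hilbert spaces alone is equivalent to property $(T)$.

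Ershov, Jaikin-Zapirain and Kassabov \cite[Theorem 1.1]{EJK} established property $(T)$ for Steinberg groups and elementary Chevalley groups of rank $\ge2$ over finitely generated rings. We obtain $\Fuc$ under exactly their hypotheses.

\begin{Theorem}\label{main}
Suppose that $\Phi$ is a reduced irreducible classical root system of rank $\ge 2$ and $R$ is a finitely generated ring, commutative unless $\Phi$ has type $A$. Then $\St_\Phi(R)$, and hence its quotient $\mathbb E_\Phi(R)$, has property $\Fuc$.
\end{Theorem}

In particular, $\EL_n(\Z\la t_1,\dots,t_m\ra)$ has $\Fuc$ for all $n\ge3$ and all $m$.

\begin{Remark}
A uniformly bounded representation on a superreflexive space preserves an equivalent uniformly convex norm \cite{BFGM}. So the theorem also gives fixed points for all uniformly Lipschitz affine actions on superreflexive spaces.
\end{Remark}

\subsection{Summary of prior work}
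Property $(T)$ for $\EL_n(R)$, $n\ge3$, is due to Shalom and Vaserstein for commutative $R$ (see \cite{Sh}), and to Ershov and Jaikin-Zapirain \cite{EJ} in general. Bader, Furman, Gelander and Monod \cite{BFGM} conjectured that higher rank groups over local fields and their lattices have $\Fuc$. The non-Archimedean case follows from work of Lafforgue \cite{La} and Liao \cite{Li}. The Archimedean case was settled by Oppenheim \cite{Op1} and by de Laat and de la Salle \cite{LS}.

The closest earlier result is Oppenheim's theorem \cite[Theorem 1.1]{Op2}, which is Theorem~\ref{main} for \emph{commutative} $R$ and $\Phi\ne B_2$ (recall that $B_2=C_2$). For noncommutative rings, Mimura \cite{Mi} treated special classes of spaces such as $L^p$-spaces, and reduced the general problem to a statement about root subgroups.

\subsection{Groups graded by root systems and the method of proof}
The proof has two parts. One passes from the root subgroups to the whole group.

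\begin{Theorem}\label{graded}
Let $\{X_\gamma\}$ be a strong grading of a group $G$ by a regular root system $\Phi$. Let $G$ act by affine isometries on a uniformly convex space $E$, so that each $X_\gamma$ has bounded orbits. Then the fixed point set $E^G$ is nonempty, and
$$\dist(v,E^G)\le K\sup\{\|gv-v\|: g\in\textstyle\bigcup X_\gamma\}\qquad (v\in E),$$
where $K$ depends only on $\Phi$ and on the modulus of convexity of $E$.
\end{Theorem}

For unitary representations this is \cite[Theorem 5.1]{EJK}. A qualitative version is in \cite{Op2}, and our proof follows the minimal distance argument of \cite{Sh,Mi,Op2}. We add the uniform constant, with no finite generation hypothesis.

The main work is to show that the root subgroups have bounded orbits. As in \cite{Op1,Op2,LS}, we average over growing pieces of the root subgroups and prove that the averages converge. The difficulty is that the degree $d$ part of a free ring has exponentially large rank, while the available gain is $\theta^d$ with $\theta<1$ arbitrarily close to $1$. So one cannot add monomials one at a time. Instead we prove an estimate for nilpotent groups generated by two subgroups which is independent of the size of those subgroups (Theorem~\ref{nilp}). It is a Banach counterpart of \cite[Theorem 2.8]{EJK}. It lets us add all monomials of a given degree at once, and it shows that displacements grow only polynomially in $d$.

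\subsection{Beyond uniform convexity}
Every infinite group $G$ acts without fixed points on the affine hyperplane $\{f\in\ell^1(G):\sum f=1\}$. The natural limit for results like Theorem~\ref{main} is therefore the class of spaces which do not contain the spaces $\ell^1_k$ uniformly. These are the spaces of \emph{nontrivial type}, and they need not be reflexive. They are covered for higher rank non-Archimedean groups in \cite{La,Li}, and for $\SL_3(\R)$ in \cite{Ya}. We reach this class in large rank.

\begin{Theorem}\label{type}
For every Banach space $E$ of nontrivial type and every $m$ there is $n_0$ such that $\St_n(R)$ has $(F_E)$ for all $n\ge n_0$ and all rings $R$ generated by $m$ elements.
\end{Theorem}

If $R\cong\Mat_2(R)$, as for the Leavitt algebra $L_{\F_2}(1,2)$, then $\EL_n(R)\cong\EL_{2n}(R)$ for $n\ge3$. For finitely generated rings of this kind, $\EL_n(R)$ therefore has $(F_E)$ for every $n\ge 3$ and every $E$ of nontrivial type. We do not know whether the same is true of all the groups in Theorem~\ref{main}.

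\subsection{Application to super-expanders}
Our last result strengthens \cite[Theorem 9.3]{EJK}.

\begin{Theorem}\label{mother}
Some finitely generated group with property $\Fuc$ maps onto every finite simple group of Lie type and rank $\ge2$.
\end{Theorem}

Cayley graphs of finite quotients of a finitely generated group with $\Fuc$ are \emph{super-expanders}: they satisfy a uniform Poincar\'e inequality in each uniformly convex space \cite[Theorem 2.4]{Mi}. Thus Theorem~\ref{mother} proves all three parts of Mimura's unbounded rank super-expanders conjecture \cite[Conjecture 1.7]{Mi}, the strongest of which asks for such a group in rank $\ge3$. For the groups $\SL_{3k}(\F_q)=\EL_3(\Mat_k(\F_q))$, Theorem~\ref{main} alone suffices.

\section{Preliminaries}

\subsection{Displacement and averaging}
An \emph{action} always means an affine isometric action, and $\pi$ denotes its linear part. For a subset $A$ of the acting group put
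$$\disp_A(v)=\sup_{g\in A}\|gv-v\|.$$
Then $\disp_{AB}\le\disp_A+\disp_B$ and $\disp_A(v)\le\disp_A(w)+2\|v-w\|$. We call $A$ \emph{bounded} if $\disp_A$ is finite. A product of finitely many bounded sets is bounded. A finitely supported probability measure $\mu$ on the group acts by the $1$-Lipschitz affine map $v\mapsto\mu v=\sum\mu(g)gv$.

Given $\delta:(0,2)\to(0,1)$, we say that $E$ is \emph{$\delta$-convex} if $\|x+y\|\le2(1-\delta(\eps))$ whenever $\|x\|,\|y\|\le1$ and $\|x-y\|>\eps$. Until the end of \S\ref{sec:st}, $\delta$ is fixed and all spaces are $\delta$-convex, hence reflexive. By the Ryll-Nardzewski theorem, a bounded subgroup $H$ fixes a point in the closed convex hull of each orbit $Hv$. In particular $\dist(v,E^H)\le\disp_H(v)$.

\begin{Lemma}\label{proj}
Let $H$ be a bounded amenable subgroup. The closed convex hull of $Hv$ contains exactly one $H$-fixed point $P_Hv$, and the map $P_H$ is affine and $1$-Lipschitz. Moreover:
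\begin{itemize}
\item[(a)] $P_Hh=P_H$ for $h\in H$, and $P_HP_{H'}=P_{H'}P_H=P_H$ for $H'\le H$.
\item[(b)] $P_H$ commutes with the normalizer of $H$. If $H'$ is bounded, amenable and normalizes $H$, then $P_HP_{H'}=P_{H'}P_H=P_{HH'}$.
\end{itemize}
\end{Lemma}
\begin{proof}
Take a net of finitely supported probability measures $\nu_i$ on $H$ with $\|\nu_ih-\nu_i\|_1\to0$ for all $h\in H$. Let $w$ be a fixed point in the hull, and choose $\mu$ on $H$ with $\|\mu v-w\|\le\eps$. Then $\|\nu_i\mu v-w\|\le\eps$ and $\|\nu_i\mu v-\nu_iv\|\to0$. Hence $w=\lim\nu_iv$. This gives uniqueness and the first assertion. Parts (a) and (b) follow from uniqueness and this limit formula.
\end{proof}

\begin{Lemma}\label{transl}
Assume that $G$ is generated by bounded subgroups, or that $\Hom(G,\R)=0$. If $g\in G$ and $u=gv-v$ is fixed by $\pi(G)$, then $u=0$.
\end{Lemma}
\begin{proof}
The set $\{\phi\in E^*:\|\phi\|\le1,\ \phi(u)=\|u\|\}$ is nonempty, convex, weakly compact and invariant. So it contains a $G$-invariant functional $\phi$. Then $h\mapsto\phi(hv-v)$ is a homomorphism $G\to\R$, and it vanishes under either assumption.
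\end{proof}

\subsection{Ultraproducts}
A \emph{marked action} is an action of a group $G$ together with bounded subsets $A_1,\dots,A_k$ whose union $\Sigma$ generates $G$. Consider a sequence of marked actions of groups $G_n$ on spaces $E_n$, with the same $k$, and choose origins $o_n\in E_n$ with $\sup_n\disp_{\Sigma_n}(o_n)<\infty$. Fix a free ultrafilter $\omega$. The sets $A_i=\prod_\omega A_{i,n}$ generate a subgroup of $\prod_\omega G_n$. This subgroup acts on the Banach ultraproduct of the $E_n$, which is again $\delta$-convex, and
\begin{equation}\label{ultra}
\disp_{A_i}((v_n))=\lim_\omega\disp_{A_{i,n}}(v_n).
\end{equation}
A class of marked actions is \emph{closed} if it is stable under this construction and under rescaling of the norm. The next lemma is a form of a standard argument going back to Gromov and Shalom; compare \cite{Mi}.

\begin{Lemma}\label{limit}
Let $\mathcal A$ be a closed class.
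\begin{itemize}
\item[(a)] If $\inf\disp_\Sigma=0$ for every action in $\mathcal A$, then there is $K$ such that $E^G\neq\emptyset$ and $\dist(v,E^G)\le K\disp_\Sigma(v)$ for all these actions and all $v$.
\item[(b)] Take an action in $\mathcal A$ marked by subgroups, and put $D_{ij}=\dist(E^{A_i},E^{A_j})$. Suppose that $\disp_\Sigma(v)\le C\|v-w\|$ for all $v\in E^{A_1}$ and $w\in E^{A_2}$. Then there is an action in $\mathcal A$ in which $D_{12}$ is unchanged and is attained, and no $D_{ij}$ has decreased.
\end{itemize}
\end{Lemma}
\begin{proof}
(a) We claim that for some $K'$, every $v$ admits $v'$ with $\|v'-v\|\le K'\disp_\Sigma(v)$ and $\disp_\Sigma(v')\le\frac12\disp_\Sigma(v)$. Otherwise, after rescaling, we find for each $n$ an action and a point $o_n$ such that $\disp_\Sigma(o_n)=1$ and $\disp_\Sigma>\frac12$ on the ball of radius $n$ about $o_n$. In the ultraproduct $\disp_\Sigma\ge\frac12$ everywhere, a contradiction. Iterating the claim gives (a) with $K=2K'$.

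(b) Choose $v_n\in E^{A_1}$ and $w_n\in E^{A_2}$ with $\|v_n-w_n\|\to D_{12}$, and take the ultrapower with origins $v_n$. By \eqref{ultra} and the inequality $\dist(u,E^{A_i})\le\disp_{A_i}(u)$, each fixed point of the new $A_i$ is represented by a sequence in $E^{A_i}$. So no distance decreases, and the pair $(v_n),(w_n)$ realizes $D_{12}$.
\end{proof}

\section{Estimates in nilpotent groups}

Let $X$ and $Y$ be bounded subgroups. A \emph{closest pair} for $(X,Y)$ is a pair $(v,w)\in E^X\times E^Y$ with $\|v-w\|=\dist(E^X,E^Y)$. The following is Shalom's parallelogram argument \cite{Sh,Mi}.

\begin{Lemma}\label{pair}
If $(v,w)$ is a closest pair and $g$ normalizes both $X$ and $Y$, then $gv-v=gw-w$, and this vector is fixed by $\pi(X)$ and $\pi(Y)$.
\end{Lemma}
\begin{proof}
The pair $(gv,gw)$ is also closest, and the midpoint of the two pairs lies in $E^X\times E^Y$. Strict convexity forces $gv-gw=v-w$. So $gv-v$ is a difference of two $X$-fixed points, and also of two $Y$-fixed points.
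\end{proof}

\begin{Theorem}\label{nilp}
There is $K=K(c,k,\delta)\geq 1$ such that, whenever a nilpotent group $N$ of class $\le c$ is generated by bounded subgroups $H_1,\dots,H_k$, we have
$$\disp_N(v)\le K\max_i\disp_{H_i}(v)\qquad(v\in E).$$
\end{Theorem}
\begin{proof}
By induction on $k$ it suffices to treat $N=\la X,Y\ra$. These actions, marked by $X$ and $Y$, form a closed class. We have $\disp_N(v)\le2\dist(v,E^N)$, and $\disp_{X\cup Y}(v)\le2\|v-w\|$ for $v\in E^X$, $w\in E^Y$. By Lemma~\ref{limit}, it is enough to prove that $\dist(E^X,E^Y)=0$, and we may assume that a closest pair $(v,w)$ exists.

Let $1=Z_0\le Z_1\le\dots\le Z_c=N$ be the upper central series. Suppose that $Z_i$ fixes $v$ and $w$. Then $(v,w)$ is a closest pair for $(XZ_i,YZ_i)$. Both groups are normalized by $Z_{i+1}$, so $Z_{i+1}$ fixes $v$ and $w$ by Lemmas~\ref{pair} and~\ref{transl}. By induction $N$ fixes $v$, and the distance is $0$.
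\end{proof}

\begin{Corollary}\label{angle}
There is $\theta=\theta(\delta)<1$ with the following property. If $X$ and $Y$ are bounded and $N=\la X,Y\ra$ is nilpotent of class $\le3$, then
$$\|P_XP_Yv-P_Nv\|\le\theta\|v-P_Nv\|\qquad(v\in E).$$
\end{Corollary}
\begin{proof}
Move the origin to $P_Nv$, so that $N$ acts linearly, and assume $\|v\|=1$. Put $u=P_Yv$ and $\eps=1/(2K)$, where $K=K(3,2,\delta)$. Suppose that $\|P_Xu\|>1-\delta(\eps)$. For $x\in X$ we have $\|u+xu\|\ge2\|P_Xu\|$, so $\|xu-u\|\le\eps$. Since $u$ is $Y$-fixed,
$$\|P_Xu\|\le\|u\|=\|u-P_Nu\|\le\disp_N(u)\le K\eps=\tfrac12.$$
Thus $\theta=\max\{\frac12,1-\delta(\eps)\}$ works.
\end{proof}

We now amplify $\theta$ to $\theta^r$. Factorizations of this kind are used in \cite{La,Op1}.

\begin{Proposition}\label{chain}
Let $X_1\supseteq\dots\supseteq X_r$ and $Y_1\subseteq\dots\subseteq Y_r$ be bounded subgroups generating a nilpotent group $N$ of class $\le3$. Let $Z$ be a normal subgroup of $N$. Assume that
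\begin{itemize}
\item[(i)] $Y_j$ normalizes $X_{j+1}$ for $j<r$;
\item[(ii)] $Z\subseteq\la X_j,Y_j\ra$ for all $j$.
\end{itemize}
If $\Pi$ is either $P_{X_1}P_{Y_r}$ or $P_{Y_r}P_{X_1}$, then $\|\Pi v-\Pi P_Zv\|\le\theta^r\disp_Z(v)$ for all $v$.
\end{Proposition}
\begin{proof}
By Theorem~\ref{nilp} we may assume that $N$ fixes the origin. By (i) and Lemma~\ref{proj},
$$P_{X_j}P_{Y_r}=P_{X_j}P_{X_{j+1}}P_{Y_j}P_{Y_r}=(P_{X_j}P_{Y_j})P_{X_{j+1}}P_{Y_r}.$$
Hence $P_{X_1}P_{Y_r}=(P_{X_1}P_{Y_1})\cdots(P_{X_r}P_{Y_r})$. The subspace $\ker P_Z$ is $N$-invariant, and $P_{\la X_j,Y_j\ra}$ vanishes on it by (ii). On this subspace each of the $r$ factors has norm $\le\theta$, by Corollary~\ref{angle}. Apply this to $v-P_Zv$. For the other order, reverse all products.
\end{proof}

\section{Fixed points for groups graded by root systems}

We use the terminology of \cite[\S4]{EJK}. A \emph{root system} is a finite symmetric spanning subset $\Phi$ of a real vector space, with $0\notin\Phi$. A \emph{$\Phi$-grading} of $G$ is a generating family of subgroups $\{X_\gamma\}_{\gamma\in\Phi}$ such that
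$$[X_\alpha,X_\beta]\subseteq\la X_\gamma:\gamma=a\alpha+b\beta,\ a,b\ge1\ra\qquad\text{if }\alpha\notin\R_{<0}\beta.$$
We need only the following property of strong gradings by regular root systems. It is immediate from their definition and \cite[Corollary 4.9]{EJK}.
\begin{itemize}
\item[(S)] For each root $\gamma$ there is a linear functional $f$ such that $X_\gamma$ is contained in $\la X_\beta: f(\beta)>0,\ \beta\notin\R\gamma\ra$.
\end{itemize}

Suppose that a functional $f$ is positive on $\Omega\subseteq\Phi$, and that $\Omega$ contains every root $a\alpha+b\beta$ with $\alpha,\beta\in\Omega$ and $a,b\ge1$. Order $\Omega$ by the values of $f$. The subgroups generated by final segments form a central series of $\la X_\gamma:\gamma\in\Omega\ra$. So this group is the ordered product of the $X_\gamma$, and it is nilpotent of class $\le|\Omega|$. This applies to the right-hand side of the grading condition, and to the groups $U_f=\la X_\gamma:f(\gamma)>0\ra$.

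\begin{proof}[Proof of Theorem~\ref{graded}]
Let $\mathcal F$ be the set of functionals $f$ such that $\Phi\cap\ker f$ lies in a line. It is the union of the chambers of the hyperplane arrangement dual to $\Phi$ and of their faces of codimension one. Mark the action by the finitely many groups $U_f$, $f\in\mathcal F$, and let $\Sigma$ be their union. Then $\disp_\Sigma\le|\Phi|\max_\gamma\disp_{X_\gamma}$. By (S) and Theorem~\ref{nilp}, there is $C=C(\Phi,\delta)$ such that
\begin{equation}\label{metric}
\disp_\Sigma(v)\le C\max_{\beta\notin\R\gamma}\disp_{X_\beta}(v)\qquad(\gamma\in\Phi,\ v\in E).
\end{equation}
Let $\mathcal A$ consist of all actions of $\Phi$-graded groups which have bounded root subgroups and satisfy \eqref{metric}. The product decompositions above show that an ultraproduct of such groups is graded by the ultraproducts of the root subgroups, and that its groups $U_f$ are the ultraproducts of the groups $U_f$. Together with \eqref{ultra}, this shows that $\mathcal A$ is closed.

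Take an action in $\mathcal A$ and put $D(f)=\dist(E^{U_f},E^{U_{-f}})$ for $f\in\mathcal F$. By \eqref{metric}, $\disp_\Sigma(v)\le2C\|v-w\|$ for $v\in E^{U_f}$ and $w\in E^{U_{-f}}$. By Lemma~\ref{limit}(a) it suffices to prove that $\min D=0$. By Lemma~\ref{limit}(b) we may assume that there is a closest pair $(v,w)$ for $(U_{f_0},U_{-f_0})$, where $f_0$ minimizes $D$.

Call $f\in\mathcal F$ \emph{good} if $U_f$ fixes $v$ and $U_{-f}$ fixes $w$. By minimality, $(v,w)$ is then a closest pair for $(U_f,U_{-f})$. Let $f'$ lie in a chamber, and let $f$ lie in a codimension one face of that chamber. Since $U_{\pm f}\subseteq U_{\pm f'}$, if $f'$ is good then so is $f$.

Conversely, let $f$ be good, and let $g\in X_\gamma$ with $f(\gamma)=0$. Then $g$ normalizes $U_f$ and $U_{-f}$. By Lemma~\ref{pair}, the vector $u=gv-v=gw-w$ is fixed by $\pi(X_\beta)$ for all $\beta\notin\R\gamma$. By \eqref{metric}, $\disp_\Sigma(v+tu)$ is bounded for $t\in\R$, so $u$ is fixed by $\pi(G)$. Lemma~\ref{transl} gives $u=0$. Hence $f'$ is good.

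Any two chambers are joined by a gallery, so every $f\in\mathcal F$ is good. Thus $G$ fixes $v$, and $D(f_0)=0$.
\end{proof}

\section{Steinberg groups}\label{sec:st}

In \S\S\ref{ss:Z}--\ref{ss:conv} we assume that $\Phi=A_2$, or that $\Phi=B_2$ and $R$ is commutative. Let $(\alpha,\beta)$ be any base of $\Phi$, with $\alpha$ long in type $B_2$. In type $A_2$, the commutator $[x_\alpha(t),x_\beta(u)]$ is $x_{\alpha+\beta}(\pm tu)$ or $x_{\alpha+\beta}(\pm ut)$, depending on the base. In type $B_2$,
\begin{align*}
[x_\alpha(t),x_\beta(u)]&=x_{\alpha+\beta}(\pm tu)\,x_{\alpha+2\beta}(\pm tu^2),\\
[x_{\alpha+\beta}(t),x_\beta(u)]&=x_{\alpha+2\beta}(\pm2tu).
\end{align*}
All other pairs of positive root subgroups commute.

\subsection{The ring of integers}\label{ss:Z}
\begin{Lemma}\label{integers}
The group $G=\St_\Phi(\Z)$ has $\Fuc$.
\end{Lemma}
\begin{proof}
There is a central subgroup $Z$ such that $G/Z$ is $\SL_3(\Z)$ or $\Sp_4(\Z)$; see \cite[Theorem 10.1]{Mil} and \cite{Be,Ka}. Both quotients have $\Fuc$, as do all lattices in connected simple Lie groups with finite center and real rank $\ge2$ \cite{LS}. Also $\Hom(G,\R)=0$, since $G$ has $(T)$. Let $S$ be a finite generating set of $G$. By Lemma~\ref{limit}(a) it suffices to show that $\inf\disp_S=0$ in every action.

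Put $b(g)=g\cdot0$. Let $P=\lim\pi(\nu_i)$ be the projection of Lemma~\ref{proj} for the linear action of $Z$. The formula $g*u=\pi(g)u+Pb(g)$ defines an action on $PE$. In this action $Z$ acts by translations which commute with $G$, so it acts trivially by Lemma~\ref{transl}. Hence $*$ has a fixed point $u$. In the original action, the points $v_i=\nu_i\cdot0+u$ satisfy $sv_i-v_i=\pi(\nu_i)b(s)-Pb(s)\to0$ for $s\in S$.
\end{proof}

\subsection{Polynomial growth}
Fix an action of $\St_\Phi(R)$ on $E$, and generators $t_1,\dots,t_m$ of $R$. Let $R_a$ be the additive span of the monomials of degree $\le a$, including $1$. Then $R_{a+b}$ is spanned by the products $tu$ with $t\in R_a$, $u\in R_b$. A monomial of degree $>m$ has a repeated letter. So for commutative $R$,
\begin{equation}\label{squares}
R_{a+2j}\text{ is spanned by }\{tu^2:t\in R_a,\ u\in R_j\}\qquad\text{if }a\ge m.
\end{equation}
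Put $X_\gamma(a)=x_\gamma(R_a)$ and $L(a)=\max_\gamma\disp_{X_\gamma(a)}(0)$.

\begin{Lemma}\label{growth}
$L(a)$ is finite and is bounded by a polynomial in $a$.
\end{Lemma}
\begin{proof}
The groups $x_\gamma(\Z)$ are bounded by Lemma~\ref{integers}. Let $w\in R$. In type $A_2$, the group $x_{\alpha+\beta}(\Z w)$ consists of commutators $[x_\alpha(k),x_\beta(w)]$ with $k\in\Z$, so it is bounded. In type $B_2$, the commutators $[x_{\alpha+\beta}(w),x_\beta(k)]$ show that $x_\gamma(2\Z w)$, and hence $x_\gamma(\Z w)$, is bounded for every long root $\gamma$. The commutators $[x_\alpha(kw),x_\beta(1)]$ then give the same for short roots. Since $R_a$ is a finitely generated abelian group, $L(a)<\infty$.

In type $A_2$ we have $X_{\alpha+\beta}(2a)\subseteq\la X_\alpha(a),X_\beta(a)\ra$, so $L(2a)\le KL(a)$ by Theorem~\ref{nilp}. In type $B_2$, let $a\ge m$ and consider $\la X_\alpha(6a),X_{\alpha+\beta}(6a),X_\beta(6a)\ra$. Taking $t\in R_{4a}$, $u\in R_{2a}$ in the first commutator relation and using \eqref{squares}, we see that this group contains $X_{\alpha+2\beta}(8a)$. Taking $t\in R_{6a}$, $u\in R_a$, we then see that it contains $X_{\alpha+\beta}(7a)$. The base was arbitrary, so $L(7a)\le KL(6a)$. In both cases $K$ is independent of $a$, and the lemma follows.
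\end{proof}

\subsection{Raising one degree}
Write $P_\gamma(a)$ for $P_{X_\gamma(a)}$. Given a base $(\alpha,\beta)$ and integers $0\le a,b,c,e<h$, put
$$W=\begin{cases}P_\alpha(a)P_{\alpha+\beta}(b)P_\beta(e)&\text{in type }A_2,\\
P_\alpha(a)P_{\alpha+\beta}(b)P_{\alpha+2\beta}(c)P_\beta(e)&\text{in type }B_2.\end{cases}$$

\begin{Lemma}\label{moves}
Define $W'$ and an interval $J$ of integers $j\in[0,e]$ in one of the following ways.
\begin{itemize}
\item[(i)] In type $A_2$, replace $b$ by $b+1$ in $W$, and require $0\le b+1-j\le a$.
\item[(ii)] In type $B_2$, replace $b$ by $b+1$, and require $0\le b+1-j\le a$ and $b+1+j\le c$.
\item[(iii)] In type $B_2$, replace $c$ by $c+1$, and require $m\le c+1-2j\le a$ and $c+1-j\le b$.
\end{itemize}
If $J\ne\emptyset$, then $\|Wv-W'v\|\le8\theta^{|J|}(L(h)+\|v\|)$ for all $v$. The same holds when the factors of $W$ and $W'$ are written in the reverse order.
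\end{Lemma}
\begin{proof}
For $j\in J$ put $Y_j=X_\beta(j)$, and define $X_j$ and $Z$ as follows:
$$\begin{array}{lll}
&X_j&Z\\[2pt]
\text{(i)}&X_\alpha(b+1-j)X_{\alpha+\beta}(b)&X_{\alpha+\beta}(b+1)\\
\text{(ii)}&X_\alpha(b+1-j)X_{\alpha+\beta}(b)X_{\alpha+2\beta}(c)&X_{\alpha+\beta}(b+1)X_{\alpha+2\beta}(c)\\
\text{(iii)}&X_\alpha(c+1-2j)X_{\alpha+\beta}(c+1-j)X_{\alpha+2\beta}(c)&X_{\alpha+2\beta}(c+1).
\end{array}$$
Counting degrees in the commutator relations shows that $Y_j$ normalizes $X_{j+1}$ and $Z$. Each $X_j$ centralizes $Z$. Next, $Z\subseteq\la X_j,Y_j\ra$. This is clear in (i). In (ii), the factor $x_{\alpha+2\beta}(\pm tu^2)$ of $[x_\alpha(t),x_\beta(u)]$ lies in $X_j$ for $t\in R_{b+1-j}$ and $u\in R_j$, so the other factor lies in $\la X_j,Y_j\ra$. In (iii) the two factors exchange roles, and we use \eqref{squares}. So Proposition~\ref{chain} applies with $r=|J|$.

Write $W=P_HP_\beta(e)$, where $H$ is the abelian group generated by the groups occurring in the other factors of $W$. All $X_j$ lie in $H$, and all $Y_j$ lie in $X_\beta(e)$. By Lemma~\ref{proj},
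$$W=P_H\,\Pi\,P_\beta(e),\qquad W'=P_H\,\Pi P_Z\,P_\beta(e).$$
Hence $\|Wv-W'v\|\le\theta^{|J|}\disp_Z(u)$ with $u=P_\beta(e)v$. For the reverse order the same holds with $u=P_Hv$. Finally, $\|u\|\le\|v\|+3L(h)$ and $\disp_Z(u)\le2L(h)+2\|u\|$.
\end{proof}

\subsection{Convergence of the averages}\label{ss:conv}
Fix a base $(\alpha,\beta)$, and let $\hgt$ denote the height of a root. Let $U_d^\pm$ be the product of the groups $X_{\pm\gamma}(d\hgt\gamma)$ over the positive roots $\gamma$. It is a bounded nilpotent subgroup. Put $Q_d^\pm=P_{U_d^\pm}$.

For maps $F,F':E\to E$ depending on $d$, write $F\approx F'$ if there are $C$ and $\lambda<1$ such that $\|Fv-F'v\|\le C\lambda^d(1+\|v\|)$ for all $v$ and all large $d$. By Lemma~\ref{growth}, this relation is preserved by composition on either side with any of the projections used below. Moreover, $O(d)$ applications of Lemma~\ref{moves}, each with $h=O(d)$ and $|J|\ge d/10$, lead to an equivalent map.

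\begin{Proposition}\label{cauchy}
$Q^+_{d+1}Q^-_{d+1}\approx Q^+_dQ^-_d$.
\end{Proposition}
\begin{proof}
Write $Q^\pm=Q_d^\pm$ and $T=Q^+Q^-$. Let $M$ be the product of the groups $X_\gamma((d+1)\hgt\gamma)$ over the positive roots $\gamma\ne\alpha,\beta$. We first prove
\begin{align}
Q^+P_\gamma(d+1)Q^-&\approx T\qquad(\gamma=\alpha,\beta),\label{A}\\
P_MT&\approx T.\label{B}
\end{align}
Throughout, Lemma~\ref{moves} is applied to words placed between $Q^+$ and $Q^-$. By Lemma~\ref{proj}(a), $Q^\pm$ absorbs an adjacent factor $P_{\pm\gamma}(d\hgt\gamma)$ with $\gamma>0$.

\smallskip
\emph{Case $\Phi=A_2$.} Apply (i) to the word $P_{\alpha+\beta}(2d)P_\beta(b)P_{-\alpha}(d)$ for $d\le b<2d$. Here $J=[0,d]$. We obtain $T\approx Q^+P_\beta(b)Q^-$ for $b=d+1$ and $b=2d$. By the symmetry between $\alpha$ and $\beta$, this proves \eqref{A}.

Next apply (i) to $P_\alpha(d)P_{\alpha+\beta}(b)P_\beta(2d)$ for $b=2d,2d+1$. Here $J\supseteq[d+2,2d]$. Since $M$ centralizes $U_d^+$,
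$$T\approx Q^+P_MP_\beta(2d)Q^-=P_MQ^+P_\beta(2d)Q^-.$$
The last map is unchanged by composition with $P_M$ on the left, so \eqref{B} follows.

\smallskip
\emph{Case $\Phi=B_2$.} Put $p=\lfloor3d/2\rfloor$ and $q=\lfloor13d/4\rfloor$. We make four series of applications of Lemma~\ref{moves}. In the table, an arrow marks the parameter which is raised, one unit at a time. For large $d$, the integers in the last column belong to $J$ at every step.
$$\begin{array}{cccccccc}
\text{row}&\text{base}&\text{part}&a&b&c&e&j\\[2pt]
1&(-\alpha,\alpha+\beta)&\text{(ii)}&d&d\to p&3d&2d&[d/2,\,d]\\
2&(\alpha+2\beta,-\beta)&\text{(iii)}&3d&2d&d\to d+1&d&[0,\,d/4]\\
3&(\alpha,\beta)&\text{(iii)}&d&2d&3d\to q&p&[5d/4,\,11d/8]\\
4&(\alpha,\beta)&\text{(ii)}&d&2d\to2d+2&q&p&[d+2,\,5d/4-3]
\end{array}$$
In row 1 we use the reversed word $P_{\alpha+\beta}(2d)P_{\alpha+2\beta}(3d)P_\beta(b)P_{-\alpha}(d)$. This gives \eqref{A} for $\beta$, and also $T\approx Q^+P_\beta(p)Q^-$. In row 2 the word is $P_{\alpha+2\beta}(3d)P_{\alpha+\beta}(2d)P_\alpha(c)P_{-\beta}(d)$, and we get \eqref{A} for $\alpha$. Rows 3 and 4 give
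$$Q^+P_\beta(p)Q^-\approx Q^+P_{M'}P_\beta(p)Q^-,\qquad M'=X_{\alpha+\beta}(2d+2)X_{\alpha+2\beta}(q).$$
For large $d$ we have $q\ge3d+3$, so $M'$ contains $M$ and is normalized by $U_d^+$. Thus $T\approx P_{M'}Q^+P_\beta(p)Q^-$, and \eqref{B} follows as before.

\smallskip
In both cases $M$ is normal in $U^+_{d+1}$ with abelian quotient. Put $U'=MU_d^+$. By Lemma~\ref{proj}(b), we have $P_{U'}=P_MQ^+$ and $Q^+_{d+1}=P_\alpha(d+1)P_\beta(d+1)P_{U'}$. For $\gamma=\alpha,\beta$, the same lemma and \eqref{A} give
$$P_\gamma(d+1)P_{U'}Q^-=P_MQ^+P_\gamma(d+1)Q^-\approx P_MT=P_{U'}Q^-.$$
Hence $Q^+_{d+1}Q^-_d\approx P_MT\approx T$.

Now interchange positive and negative roots and reverse all products. Lemma~\ref{moves} and the identities of Lemma~\ref{proj} are symmetric under reversal, so the same argument gives $Q_d^+Q^-_{d+1}\approx T$. Composing with $Q^+_{d+1}$ on the left, we get $Q^+_{d+1}Q^-_{d+1}\approx Q^+_{d+1}Q_d^-\approx T$.
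\end{proof}

\begin{Corollary}\label{ranktwo}
In types $A_2$ and $B_2$, every root subgroup of $\St_\Phi(R)$ is bounded.
\end{Corollary}
\begin{proof}
The points $Q_d^+Q_d^-0$ form a Cauchy sequence, and the $d$-th point is fixed by $U_d^+$. The limit is therefore fixed by $X_\gamma=\bigcup_aX_\gamma(a)$ for all $\gamma>0$. The base was arbitrary.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The standard grading of $\St_\Phi(R)$ is strong. This is \cite[Proposition 7.7]{EJK} for commutative $R$, and is immediate from the relations in type $A$. By Theorem~\ref{graded}, we need only show that the root subgroups are bounded in every action.

If $\Phi\ne G_2$, each root lies in a subsystem $\Psi$ of type $A_2$ or $B_2$. The corresponding root subgroups generate a quotient of $\St_\Psi(R)$ \cite[Proposition 7.5]{EJK}; in type $A$ this is clear for any ring. So Corollary~\ref{ranktwo} applies.

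For $\Phi=G_2$ we argue as in \cite[\S7.4]{EJK}. The long root subgroups generate a quotient of $\St_{A_2}(R)$, so they are bounded. Take a base $(\alpha,\beta)$ with $\alpha$ long. Modulo $X_{\alpha+3\beta}X_{2\alpha+3\beta}$,
$$[x_\alpha(tu),x_\beta(1)]^{-1}[x_\alpha(t),x_\beta(u)]\equiv x_{\alpha+2\beta}(\pm t(u^2-u)).$$
Hence $x_{\alpha+2\beta}((u^2-u)R)$ is bounded for each fixed $u$. The ideal generated by the elements $u^2-u$ with $u\in\{2,t_1,\dots,t_m\}$ has finite index in $R$. So $X_{\alpha+2\beta}$ is bounded, and every short root has this form for some base. \qed

\section{Spaces of nontrivial type}

This section does not use \S\S3--5. Let $E$ have nontrivial type. This property passes to the dual (see \cite[Chapter 13]{DJT}). So there are $\tau,\eta>0$ such that
$$\avg\Big\|\sum_{i=1}^k\sigma_i\phi_i\Big\|\le\tau k^{1-\eta}$$
for independent random signs $\sigma_i$ and all $\phi_i$ in the unit ball of $E^*$. Choosing norming functionals, we deduce that any finitely valued random vector $F$ in the unit ball of $E$ satisfies
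\begin{equation}\label{bessel}
\sum_{i=1}^k\|\avg(\sigma_iF)\|\le\tau k^{1-\eta}.
\end{equation}

\subsection{Heisenberg groups of large dimension}
The use of Heisenberg groups in spaces of nontrivial type goes back to Lafforgue \cite{La}. We need only the following elementary estimate.

\begin{Lemma}\label{heis}
Let $x_1,y_1,\dots,x_k,y_k,z$ be invertible linear isometries of $E$. Assume that $[x_i,y_i]=z^{\pm1}$, that $z$ commutes with all of them, and that $x_i,y_i$ commute with $x_j,y_j$ for $i\ne j$. Put $T_i=\frac14(1+x_i)(1+y_i)$. Then $\|(1-z)T_1\cdots T_k\|\le24\tau k^{-\eta}$.
\end{Lemma}
\begin{proof}
Let $\|v\|=1$ and $u_i=\prod_{j\ne i}T_jv$. Let $F=\prod_jx_j^{\eps_j}y_j^{\eps_j'}v$, where the exponents are independent and uniform in $\{0,1\}$. Apply \eqref{bessel} three times, with $\sigma_i$ equal to $(-1)^{\eps_i}$, $(-1)^{\eps_i'}$ and $(-1)^{\eps_i+\eps'_i}$. We find an $i$ such that the three vectors $\frac14(1\pm x_i)(1\pm y_i)u_i$, with signs not both $+$, have total norm at most $\rho=3\tau k^{-\eta}$. Then $u_i$, $x_iu_i$ and $y_iu_i$ all lie within $\rho$ of $T_iu_i$. So $x_i$ and $y_i$ move $u_i$ by at most $2\rho$, and $z$ moves it by at most $8\rho$. Now apply the contraction $T_i$, which commutes with $z$.
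\end{proof}

\subsection{Inserting an average}
It suffices to treat $R=\Z\la t_1,\dots,t_m\ra$. Let $M_e$ be the set of monomials of degree $\le e$, including $1$. Fix an action of $\St_n(R)$ on $E$, and the generating set $S=\{x_{ij}(t):t\in M_1\}$. From now on $n$ is large, $a=\lceil(\log n)^2\rceil$, and $C$ denotes constants depending only on $E$ and $m$.

Let $\lambda(b)$ be the largest $S$-length of an element $x_{ij}(k)$ with $|k|\le2^b$. The identity $x_{ij}(2^bk_1+k_0)=[x_{il}(2^b),x_{lj}(k_1)]x_{ij}(k_0)$ gives $\lambda(2b)\le5\lambda(b)$. Hence
\begin{equation}\label{length}
|x_{ij}(kw)|_S\le Ca^3\qquad(w\in M_3,\ |k|\le2^{8a}).
\end{equation}
Call a probability measure \emph{short} if it is supported on elements of length $\le n^C$. Write $\mu\sim\nu$ if
$$\|\mu v-\nu v\|\le n^C2^{-a}\disp_S(v)\qquad\text{for all }v.$$
This relation is preserved by convolution with short measures on either side. It holds if $\mu$ and $\nu$ are short and $\|\mu-\nu\|_1\le n^C2^{-a}$.

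Split $\{1,\dots,n\}$ into sets $I_p$, $p\in\Z/4\Z$, each of size at least $\lfloor n/4\rfloor$. Put
$$\mu(g,b)=2^{-b}\sum_{0\le k<2^b}g^k=\prod_{0\le i<b}\frac{1+g^{2^i}}2,\qquad
\mu^e_{pq}(b)=\prod_{i\in I_p,\,j\in I_q,\,w\in M_e}\mu(x_{ij}(w),b)$$
for $p\ne q$. The factors of $\mu^e_{pq}(b)$ commute. By \eqref{length}, this measure is short if $e\le3$ and $b\le8a$.

\begin{Lemma}\label{insert}
Let $p,q,s$ be distinct, let $e+e'\le3$, and let $b,b',c$ be positive integers with $c+a\le b+b'\le8a$. Let $\nu$ be the product of $\mu^e_{pq}(b)$ and $\mu^{e'}_{qs}(b')$, in either order. Then $\mu_{ps}^{e+e'}(c)\,\nu\sim\nu$.
\end{Lemma}
\begin{proof}
The two orders are treated alike, so let $\nu=\mu^e_{pq}(b)\mu^{e'}_{qs}(b')$. Fix $z=x_{ij}(ww')$ with $i\in I_p$, $j\in I_s$, $w\in M_e$ and $w'\in M_{e'}$. It commutes with all factors of $\nu$. For $h\in I_q$ put $x_h=x_{ih}(w)$ and $y_h=x_{hj}(w')$. Then $[x_h,y_h]=z$, and pairs with different $h$ commute.

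Put $r=b+b'-1$ and $Z=\pi(\mu(z,r))$. Split $I_q$ into $r$ parts, each of size at least $n/(40a)$. Let $\Theta_l$ be the product of the operators $\pi(\mu(x_h,b)\mu(y_h,b'))$ over the $l$-th part. Every integer $0\le k<r$ is a sum $k_1+k_2$ with $0\le k_1<b$ and $0\le k_2<b'$. Apply Lemma~\ref{heis} to the images under $\pi$ of $x_h^{2^{k_1}}$, $y_h^{2^{k_2}}$ and $z^{2^k}$. The remaining factors of $\Theta_l$ are contractions which can be moved to the two ends. We get
$$\|(1-\pi(z^{2^k}))\Theta_l\|\le C(a/n)^\eta.$$
Summing over $k$ gives $\|(1-Z)\Theta_l\|\le Ca(a/n)^\eta\le\frac12$ for large $n$. Up to contractions at the two ends, $\pi(\nu)$ equals $\Theta_1\cdots\Theta_r$, and all these operators commute with $Z$. Therefore $\|\pi(\nu)(1-Z)^k\|\le2^{-k}$ for $0\le k\le r$.

Let $v\in E$ and $u=v-zv$. Then $\nu v-z\nu v=\pi(\nu)u$ and $Zu=2^{-r}(v-z^{2^r}v)$. Since $1=(1-Z)^r+\sum_{k<r}(1-Z)^kZ$, we obtain from \eqref{length}
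$$\|\nu v-z\nu v\|\le2^{-r}\|u\|+2\|Zu\|\le Ca^32^{-r}\disp_S(v).$$
So $\mu(z,c)$ moves $\nu v$ by at most $Ca^32^{c-r}\disp_S(v)$, and $c-r\le1-a$. Summing over the at most $Cn^2$ factors of $\mu_{ps}^{e+e'}(c)$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{type}}
Put $A_p=\mu^1_{p,p+1}(3a)$ and $W=A_1A_3A_2A_4$. We claim that
\begin{equation}\label{inv}
sW\sim W\qquad\text{for }s=x_{ij}(t),\ i\in I_p,\ j\in I_{p+1},\ t\in M_1.
\end{equation}
Since $A_p$ commutes with $A_{p+2}$, the measure $W$ is unchanged when the indices $p$ are shifted by $2$. So we may assume that $p=1$ or $p=2$. For $p=1$ we have $\|sA_1-A_1\|_1\le2^{1-3a}$, which suffices.

Let $p=2$. Put $B=\mu^2_{13}(5a)$, $B'=\mu^2_{24}(5a)$ and $D=\mu^3_{14}(7a)$. Three applications of Lemma~\ref{insert}, and exchanges of commuting factors, give
\begin{align*}
A_1A_3A_2=A_3A_1A_2&\sim A_3BA_1A_2\sim DA_3BA_1A_2=DA_1A_3A_2B\\
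&\sim DA_1B'A_3A_2B=A_1A_3\Omega,
\end{align*}
where $\Omega=A_2BB'D$. The measure $\Omega$ is supported on the abelian group generated by the elements $x_{hl}(\cdot)$ with $h\in I_1\cup I_2$ and $l\in I_3\cup I_4$.

Let $g$ lie in the support of $A_1A_3$. By the Steinberg relations, $g^{-1}sg$ is the product of $s$ and at most $Cn^2$ elements of the following forms, with $h\in I_1$ and $l\in I_4$:
$$x_{hj}(kw),\ x_{il}(kw)\quad(w\in M_2,\ |k|\le2^{3a});\qquad x_{hl}(kw)\quad(w\in M_3,\ |k|\le2^{6a}).$$
Translation by any one of these elements, or by $s$, changes $\Omega$ by at most $2^{1-a}$ in $\ell^1$. Averaging over $g$ gives $\|sA_1A_3\Omega-A_1A_3\Omega\|_1\le Cn^22^{-a}$. This proves \eqref{inv}.

Each element of $S$ is an iterated commutator of at most four of the elements in \eqref{inv}. Hence, for large $n$ and all $v$,
$$\disp_S(Wv)\le n^C2^{-a}\disp_S(v)\le\tfrac12\disp_S(v).$$
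Also $\|Wv-v\|\le n^C\disp_S(v)$, since $W$ is short. So $W^kv$ converges, as $k\to\infty$, to a fixed point. \qed

\section{Application: a mother group with property $\Fuc$}

\begin{Definition}
A subset of a group is \emph{controlled} if it lies in a product of finitely many sets, each of which is finite or is a subgroup with $\Fuc$.
\end{Definition}

Controlled sets are bounded in every action on a uniformly convex space. So a finite direct product of groups with $\Fuc$ has $\Fuc$. By Theorem~\ref{graded}, so does any group which is strongly graded by a regular root system and has controlled root subgroups.

\begin{proof}[Proof of Theorem~\ref{mother}]
In \cite[\S9]{EJK} a finitely generated group is constructed which maps onto all the simple groups in question. It is a finite direct product of finite groups and of quotients of the groups listed below. Their gradings are shown to be strong in \cite[\S\S7--8]{EJK}, whose notation we keep. It remains to check that their root subgroups are controlled.

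\emph{1. The groups $\St_\Phi(\Z[t])$.} These are covered by Theorem~\ref{main}.

\emph{2. The groups $\St_{A_3}(R;M,N)$ of \cite[\S8.8]{EJK}.} The root subgroups with indices $i,j\le3$ generate a quotient of $\St_3(R)$. If $m_1,\dots,m_k$ generate the left ideal $M$, then
$$x_{i4}\Big(\sum_lr_lm_l\Big)=\prod_l[x_{ij}(r_l),x_{j4}(m_l)].$$
So $x_{i4}(M)$ is controlled, and likewise $x_{4i}(N)$.

\emph{3. The twisted groups graded by $B_n$, $C_n$ or $BC_n$ with $n\ge3$, and those of types ${}^3D_4$ and ${}^2E_6$.} For these groups, relative property $(T)$ is proved in \cite[\S\S8.3--8.5, 8.8]{EJK} by placing each root subgroup in a bounded product. The factors are finite sets, quotients of groups $\St_3(R')$ with $R'$ finitely generated, and quotients of groups from item 2 or treated earlier within the present item. Taking the groups in the same order, we see that their root subgroups are controlled.

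\emph{4. The unitary groups of rank $2$.} The rings $R$ used for these in \cite[\S9.2]{EJK} are commutative, and are finite modules over their finitely generated subrings $R'$ of symmetric elements. In $\St^{-1}_{C_2}(R,*)$, the root elements with parameters in $R'$ generate a quotient of $\St_{B_2}(R')$, which contains the long root subgroups. In the relation
$$[z_\alpha(r),z_\beta(s)]=z_{\alpha+\beta}(-sr)z_{\alpha+2\beta}(srs^*),$$
let $r$ run over $R'$ and $s$ over finitely many module generators. This shows that the short root subgroups are controlled. For the group $\St_{BC_2}(R,*)$ used there, \cite[\S8.3]{EJK} shows that the long and double root subgroups generate a quotient of $\St_{C_2}^{-1}(R,*)$, and that the short ones lie in bounded products of these and of finite sets.

\emph{5. The group of type ${}^2F_4$ of \cite[\S8.7]{EJK}.} Here $R$ has characteristic $2$ and $r^{**}=r^2$. The roots of $\overline{F_4}$ lying over the eight long roots form two regular octagons in orthogonal planes. So the long root elements $z_{3,i}(r)$, $i\in\Z/8\Z$, satisfy
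$$[z_{3,i}(r),z_{3,i+3}(s)]=z_{3,i+1}(r^*s)\,z_{3,i+2}(rs^*),$$
and they commute when their indices differ by at most $2$. Fix a parity. The elements $z_{3,i}(r)$ with $i$ of that parity, and $z_{3,i}(r^*)$ with $i$ of the other parity, satisfy the relations of $\St_{B_2}(R)$. Using both parities, we see that all long root subgroups are controlled. The relation $[z_{3,i}(r),z_{2,i+3}(1)]=z_{2,i+2}(r)$ gives the same for the double root subgroups. Finally, it is shown in \cite[\S8.7]{EJK} that the short root subgroups lie in bounded products of long and double root subgroups and finite sets.
\end{proof}

\end{document}
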